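# Smooth monotone mean field games without classical solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that second-order mean field games with the monotone coupling $m^r$ have classical solutions for every $r>0$. Whenever $d\ge C(1+1/r)$, there are a smooth uniformly convex Hamiltonian $H(p)$ and smooth data on $\mathbb T^d$ for which no classical solution exists. At the price of increasing $C$, the Hessian of $H$ can be taken arbitrarily close to the identity. In high dimensions, the known regularity condition $r<2/(d-2)$ is therefore optimal up to a constant factor. The stationary conjecture also fails.

## 1. Introduction

Consider the mean field game system on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$:

$$
\begin{cases}
-\partial_tu-\Delta u+H(Du)=m^r,\\
\partial_tm-\Delta m-\operatorname{div}(m\,DH(Du))=0,\\
m(0)=m_0,\qquad u(T)=u_T .
\end{cases}\tag{1}
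$$

A *classical solution* is a pair $u,m\in C^{2,1}(\mathbb T^d\times[0,T])$ with $m\geq0$.

### Previous results

If $m^r$ is replaced by a smoothing coupling, classical solutions exist [LL]. Cirant and Goffi [CG1] extended this to the diffusion $(-\Delta)^s$, $s>1/2$. Whether the smoothing can be dispensed with has remained open even for the Laplacian.

System (1) has a well-developed weak theory [P, CGPT]. Smoothness is known in the following cases; see the survey [Go].

- For $H=|p|^2/2$ it holds for all $r$ and $d$, by the Hopf–Cole transform [CLLP].
- For $H\sim|p|^\gamma$ with $\gamma<(d+2)/(d+1)$, it holds for all $r$. It also holds for fixed data and short horizons.
- For uniformly convex $H$ of quadratic growth, it holds if $d\le2$ or $r<2/(d-2)$ [CG2, Theorem 1.4], following work of Lions and of Gomes, Pimentel and Sánchez-Morgado [GPS]. Other growth rates are treated in [CG2, Ci].
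- For the stationary system it holds if $r<\gamma'/(d-2-\gamma')$, where $\gamma'=\gamma/(\gamma-1)$ [GP]. Kong [K] studies the endpoint for $\gamma>2$.

Cirant and Goffi [CG2, after Theorem 1.4] raise the conjecture that no restriction on $r$ is needed in any dimension. The 2026 survey [Go] lists this as open in both the time-dependent and stationary settings. It expects a positive answer for Hamiltonians of quadratic growth.

### New results

For $\delta\in(0,1/2]$, consider the condition

$$
H(0)=0,\qquad DH(0)=0,\qquad (1-\delta)I\le D^2H\le(1+\delta)I. \tag{2}
$$

There is a constant $C_\delta$ such that the next three statements hold whenever

$$
r>0,\qquad d\ge C_\delta\,(1+1/r).
$$

**Theorem 1.** *There exist $H\in C^\infty(\mathbb R^d)$ satisfying (2), a horizon $T>0$, and $m_0,u_T\in C^\infty(\mathbb T^d)$ with $m_0>0$ and $\int m_0=1$, such that (1) has no classical solution. Such examples exist with arbitrarily small $T$.*

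*For the same $H$ and $T$, there is a sequence of data, convergent in $C^\infty$ and with uniformly positive initial densities, whose classical solutions satisfy $\max m\to\infty$.*

**Theorem 2.** *Let $d$ be even. There are a $2$-homogeneous Hamiltonian $\bar H$, smooth and satisfying the Hessian bounds in (2) away from $0$, and functions $\varphi_1,\varphi_2\in C^\infty(\mathbb S^{d-1})$ with $\varphi_2>0$, such that*

$$
\bar u=-\tfrac1r\log|x|+\varphi_1(x/|x|),\qquad \bar m=|x|^{-2/r}\varphi_2(x/|x|)
$$

*is a time-independent solution of the two equations in (1) on $\mathbb R^d\setminus\{0\}$.*

**Corollary 3.** *There are a smooth $H$ satisfying (2), and smooth $b,V$ on $\mathbb T^d$, for which the system*

$$
-\Delta u+H(Du)+b\cdot Du+\lambda=m^r+V,\qquad
\Delta m+\operatorname{div}\big(m(DH(Du)+b)\big)=0,\qquad \int m=1
$$

*has no classical solution $(u,m,\lambda)$.*

These examples satisfy the structural hypotheses of [CG2] and [Go]. The conjecture thus fails already for the linear coupling $r=1$. If $d\ge2C_\delta$, it fails for every $r\ge 2C_\delta/d$, which matches the known positive range up to a constant factor.

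The constant $C_\delta$ is not explicit, and $H$ is part of the construction. We do not settle low dimensions such as $d=3$, or the particular Hamiltonians $|p|^\gamma$ with $\gamma\neq2$.

### Method

Section 2 proves Theorem 2. Under $O(d/2)\times O(d/2)$ symmetry, the limit $d\to\infty$ has an explicit singular solution. The limit is degenerate along a cone, which we cross by treating $H$ as an additional unknown. Designing the nonlinearity around a singular solution is familiar from the calculus of variations [MS]. Our use of a differential right inverse follows an idea of Gromov [Gr, §2.3].

This solution is singular at all times, so it does not yet give Theorem 1. Section 3 shows that, near it, zooming in at a space-time point is approximated by a compact linear operator. There are then only finitely many unstable directions. Section 4 controls them with *smooth* initial and terminal data, by a degree argument of the kind used in blow-up constructions [MZ].

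## 2. The singular profile

Notation introduced in this section is local to it.

### 2.1. Reduction to ODEs

Write $x=(y,z)\in\mathbb R^{d/2}\times\mathbb R^{d/2}$, with $|y|=\rho\cos\theta$ and $|z|=\rho\sin\theta$. Put

$$
a=\delta/2,\qquad \varepsilon=\frac1{d-2},\qquad \nu=\frac\varepsilon r,\qquad c=\cot2\theta .
$$

It suffices to construct a solution whenever $\varepsilon$ and $\nu$ are small in terms of $\delta$. We use the Hamiltonians

$$
H_h(p)=\tfrac{1+a}2|p_y|^2+\tfrac{1-a}2|p_z|^2+|p|^2h(\psi(p)),\qquad \psi(p)=\arctan\frac{|p_z|}{|p_y|},
$$

where $h$ is supported in a compact interval $J\subset(0,\pi/2)$. In operator norm,

$$
\|D^2H_h-I\|\le a+C_J\|h\|_{C^2}, \tag{3}
$$

with $C_J$ independent of $d$. We look for a solution of the form

$$
\bar u=\frac1r\Big(-\log\rho+\int_0^\theta P\Big),\qquad
\bar m^r=\frac{d-2}{r}\,\rho^{-2}e^{w(\theta)}.
$$

Let $p=-e_\rho+Pe_\theta$, $K=H_h(p)$ and $\beta=DH_h(p)\cdot e_\theta$. Euler's identity gives $DH_h(p)\cdot e_\rho=\beta P-2K$. Using

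$$
\operatorname{div}\big(\rho^{-k}(F_1e_\rho+F_2e_\theta)\big)=\rho^{-k-1}\big[(d-1-k)F_1+F_2'+(d-2)cF_2\big],
$$

the two equations become

$$
\begin{aligned}
\varepsilon P'+cP&=1-e^w+\nu K,\\
\varepsilon j'+cj&=(1-2\nu)(2+2K-\beta P)-\nu(j-\beta)j,\\
w'&=j-\beta .
\end{aligned}\tag{4}
$$

With $\eta=\cos2\theta$, the values of $K$ and $\beta$ for $h=0$ are

$$
2K_0=1+a\eta+2aP\sin2\theta+(1-a\eta)P^2,\qquad
\beta_0=a\sin2\theta+(1-a\eta)P.
$$

### 2.2. The limit solution

Take $\varepsilon=\nu=0$ and $h=0$, and write $e^{-w}=Y(\eta)$. Then (4) reduces to

$$
P=\sin 2\theta\,\frac{Y-1}{\eta Y},\qquad 2\eta^2\frac{dY}{d\eta}=(2\eta+a)Y+\eta-a .
$$

A smooth solution on $[-1,1]$ is

$$
Y=1-\frac{3\eta}a+\frac{15\eta}a\,e^{-a/(2\eta)}\mathbf 1_{\{\eta>0\}}.
$$

It is positive. This is clear for $\eta<a/3$, and for $\eta\ge a/3$ it follows from $15e^{-3/2}>3$. Let $P_*,w_*$ be the resulting smooth functions on $[0,\pi/2]$.

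Set $\Omega=P'-1-P^2$. At $\theta=\pi/4$,

$$
w_*=0,\qquad P_*=-3/a,\qquad \Omega_*=9/a^2-1>0 .
$$

At this point the components of $p$ along $y/|y|$ and $z/|z|$ are $(3/a-1)/\sqrt2$ and $-(3/a+1)/\sqrt2$. As long as these signs persist,

$$
\frac{d}{d\theta}\psi(p)=\frac{\Omega}{1+P^2}.
$$

Write $I_s=[\pi/4-sb,\pi/4+sb]$. For small $b$, the function $\psi_*=\psi(p_*)$ has positive derivative on $I_4$ and takes values in $(0,\pi/2)$ there. Choose $J$ to contain $\psi_*(I_4)$ in its interior.

### 2.3. Crossing the cone $\theta=\pi/4$

For $P$ close to $P_*$ on $I_2$, prescribing $h$ on $\psi(p(I_2))$ is equivalent to prescribing

$$
k(\theta)=(1+P^2)\,h(\psi(p)). \tag{5}
$$

Since $p'=-Pe_\rho+(P'-1)e_\theta$, the chain rule and Euler's identity give

$$
K=K_0+k,\qquad \beta=\beta_0+\frac{k'-2Pk}{\Omega}.
$$

Define $w=\log(1-cP-\varepsilon P'+\nu K)$ and $j=w'+\beta$. On $I_2$, system (4) is then the single equation

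$$
\mathcal E(P,k):=\varepsilon j'+(c+\nu w')j-(1-2\nu)(2+2K-\beta P)=0 .
$$

Let $C_0^\infty(I_2)$ denote the smooth functions that vanish to infinite order at both endpoints.

**Lemma 2.1.** *If $b$ is small, there is a continuous map $(\varepsilon,\nu,Q,g)\mapsto(f,k)\in C_0^\infty(I_2)^2$ such that*

$$
\mathcal E(Q+f,k)=\mathcal E(Q,0)+g .
$$

*It is defined near $(0,0,P_*,0)$ in $\mathbb R^2\times C^\infty(I_2)\times C_0^\infty(I_2)$ and vanishes at that point.*

*Proof.* We first construct a right inverse of the linearization that is a differential operator.

By the *base point* we mean $\theta=\pi/4$, $\varepsilon=\nu=0$, together with the jet of $(P_*,0)$ there. Call a coefficient *regular* if it is a smooth function of $\theta,\varepsilon,\nu$ and a finite jet of $(P,k)$ near the base point. Let $\mathcal D$ be the ring of differential operators in $\partial=d/d\theta$ with regular coefficients. Products below are compositions.

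By inspection, the linearizations of $\mathcal E$ in $P$ and $k$ have the form

$$
\mathcal A=\varepsilon^2\partial^3A_3+\varepsilon\partial^2A_2+\partial A_1+A_0,\qquad
\mathcal B=\varepsilon\partial^2B_2+\partial B_1+B_0,
$$

with regular $A_i,B_i$. When $\varepsilon=\nu=0$ and $k=0$,

$$
A_3=-e^{-w},\qquad A_2=-2ce^{-w},\qquad B_2=\frac1\Omega,\qquad B_1=\frac{c+P}\Omega,
$$

$$
\mathcal Af=-c\,(ce^{-w}f)'+\big(c(1-a\eta)-a\sin2\theta\big)f .
$$

At the base point, therefore, $(A_3,A_2,A_1,A_0)=(-1,0,0,-a)$.

We compute modulo the right ideal $\mathcal A\mathcal D+\mathcal B\mathcal D$. With $\lambda_i=-B_i/B_2$,

$$
\varepsilon\partial^2\equiv L:=\partial\lambda_1+\lambda_0,
$$

and $\lambda_1=3/a$ at the base point. Multiplying on the right by $\varepsilon\partial$ gives $\varepsilon^2\partial^3\equiv L\lambda_1+\varepsilon L_1$, where $L_1\in\mathcal D$ has order at most one. Hence

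$$
0\equiv\mathcal A\equiv\partial\gamma_1+\gamma_0,
$$

where the $\gamma_i$ are regular, with base values $\gamma_1=-\lambda_1^2$ and $\gamma_0=-\lambda_0\lambda_1-a$.

It follows that $\partial\equiv\omega:=-\gamma_0/\gamma_1$, and then that $\partial^2\equiv\omega\partial\equiv\omega^2-\omega'$. Thus

$$
0\equiv\varepsilon\partial^2-L\equiv\varepsilon(\omega^2-\omega')-\omega\lambda_1-\lambda_0 .
$$

The right side is a regular function with base value $a/\lambda_1\neq0$. So the ideal contains $1$. That is, $\mathcal AR_1+\mathcal BR_2=1$ for some $R_1,R_2\in\mathcal D$. For small $b$, these operators are defined on all of $I_2$ when $(\varepsilon,\nu,P,k)$ is near $(0,0,P_*,0)$. They preserve $C_0^\infty(I_2)$.

We now use the Nash–Moser theorem [H, Theorem III.1.1.3]: if a smooth tame map $F$ between tame Fréchet spaces has a smooth tame family of right inverses for its derivative, then $F$ has a smooth local right inverse through each point. The spaces $C^\infty(I_2)$ and $C_0^\infty(I_2)$ are tame, and nonlinear differential operators are smooth tame maps [H, §§II.1.3, II.2.2]. Apply the theorem to

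$$
F(\varepsilon,\nu,Q,f,k)=\big(\varepsilon,\nu,Q,\ \mathcal E(Q+f,k)-\mathcal E(Q,0)\big).
$$

Its last component lies in $C_0^\infty(I_2)$. Its derivative is triangular, so $(R_1,R_2)$ supplies the required right inverses. ∎

Fix such a $b$.

### 2.4. Solutions away from the cone

A direction $\psi(p)$ attained on $I_2$ may be attained again outside $I_4$. We must therefore allow for the effect of $h$ there. Let

$$
\mathcal K=\{h\in C^2(\mathbb R):\ \operatorname{supp}h\subset J,\ \|h\|_{C^2}\le\delta_1\}.
$$

Fix a smooth function $\vartheta$ equal to $0$ on $I_3$ and to $1$ outside $I_4$. The *outer system* is (4) on $O=[0,\pi/2]\setminus\operatorname{int}I_1$, with $K$ and $\beta$ replaced by $K_0+\vartheta(K-K_0)$ and $\beta_0+\vartheta(\beta-\beta_0)$.

For $\varepsilon=\nu=0$ this is a regular scalar ODE for $w$, because $1/c$ is smooth on $O$. If $\delta_1$ is small, its solution $w^h$ that agrees with $w_*$ on $I_3\cap O$ exists on all of $O$. It depends continuously on $h$ and is within $O(\delta_1)$ of $w_*$. Let $P^h,j^h$ be the corresponding functions. We also require $C_J\delta_1\le a$.

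**Lemma 2.2.** *For small $\varepsilon,\nu>0$ and $h\in\mathcal K$, the outer system has a solution, continuous on $O$, with $P=j=0$ at $0$ and $\pi/2$. As $(\varepsilon,\nu)\to0$, it converges to $(P^h,j^h,w^h)$ uniformly on $O$, and in $C^\infty$ on compact subsets of $\operatorname{int}I_3\setminus I_1$. The convergence is uniform in $h$. In both topologies the solution depends continuously on $h$.*

*Proof.* We treat $[0,\pi/4-b]$, where $c\geq c_0>0$. The other component is handled in the same way, integrating from $\pi/2$.

The bounded solution of $\varepsilon f'+cf=g$ is

$$
T_\varepsilon g(\theta)=\frac1\varepsilon\int_0^\theta\Big(\frac{\sin2s}{\sin2\theta}\Big)^{1/(2\varepsilon)}g(s)\,ds .
$$

This is the average of $g/c$ against a probability measure on $[0,\theta]$, which gives $[0,\theta-s]$ mass at most $e^{-c_0s/\varepsilon}$. Consequently $T_\varepsilon g\to T_0g:=g/c$ uniformly, for $g$ in bounded sets of Lipschitz functions. Also $\|T_\varepsilon g\|_\Lambda\le \|g\|_\Lambda/c_0$, where $\|g\|_\Lambda=\sup e^{-\Lambda\theta}|g|$ and $\Lambda\geq0$.

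Write the system as the fixed point problem

$$
\begin{aligned}
P&=T_\varepsilon[1-e^w+\nu K],\\
j&=T_\varepsilon[(1-2\nu)(2+2K-\beta P)-\nu(j-\beta)j],\\
w&=w^h(0)+\textstyle\int_0^\theta(j-\beta).
\end{aligned}
$$

Truncate the nonlinearities outside a neighbourhood of the range of all the limit solutions, so that they are Lipschitz uniformly in $h$. Denote the $\|\cdot\|_\Lambda$-differences of two inputs by $d_P,d_j,d_w$. The outputs differ by at most

$$
C(d_w+\nu d_P),\qquad C(d_P+\nu d_j),\qquad C\Lambda^{-1}(d_P+d_j).
$$

For large $\Lambda$ and small $\nu$, the map is therefore a uniform contraction for the distance $d_w+d_P/(4C)+d_j/(4C)^2$. The limit solution is a fixed point up to an error tending to zero. This proves existence, uniform convergence and continuous dependence, and shows that the truncation is inactive.

It remains to bound derivatives inside $I_3$, where the system does not involve $h$. Suppose that derivatives up to order $n$ are bounded on compact subsets. The third equation bounds $w^{(n+1)}$. The function $f=P^{(n+1)}$ satisfies

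$$
\varepsilon f'+(c+O(\nu))f=O(1).
$$

By the mean value theorem, $f$ is bounded at some point of any fixed subinterval. The equation then bounds it to the right of that point. The same argument now applies to $j^{(n+1)}$. Induction and interpolation finish the proof. ∎

### 2.5. Proof of Theorem 2

Given $h\in\mathcal K$, let $P$ be the outer solution. On $I_2$ put $Q=P_*+\chi(P-P_*)$, where the fixed cutoff $\chi$ vanishes near $I_1$ and equals $1$ near $\partial I_2$. Then $\mathcal E(Q,0)$ vanishes near $\partial I_2$. It tends to zero in $C^\infty(I_2)$ as $(\varepsilon,\nu)\to0$, uniformly in $h$.

Apply Lemma 2.1 with $g=-\mathcal E(Q,0)$, and redefine $P=Q+f$ on $I_2$. Since $f$ and $k$ are flat at the endpoints, $P,w,j$ join the outer solution smoothly. Define $\tilde h$ from $k$ by (5), and extend it by zero.

For small $\varepsilon,\nu$, the map $h\mapsto\tilde h$ sends $\mathcal K$ continuously into a subset of $\mathcal K$ that is bounded in $C^3$. Schauder's theorem gives a fixed point $h$. Put $\bar H=H_h$.

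The function $\psi(p)$ is strictly increasing on $I_{5/2}$ and is within $O(\delta_1)+o(1)$ of $\psi_*$ on $I_4$. If $\delta_1$ was chosen small enough, its values on $I_4\setminus I_2$ avoid $\psi(p(I_2))\supset\operatorname{supp}h$. The factor $\vartheta$ thus has no effect, and (4) holds on all of $(0,\pi/2)$. By (3), $\bar H$ has the required Hessian bounds.

The functions $\bar u,\bar m$ are locally Lipschitz on $\mathbb R^d\setminus\{0\}$. They solve the equations away from $\{y=0\}\cup\{z=0\}$. This set has codimension at least two and the fluxes are locally bounded, so the equations hold weakly on $\mathbb R^d\setminus\{0\}$. Since $D\bar u\ne0$ and $\bar m>0$, elliptic bootstrapping gives smoothness there. ∎

## 3. Solutions close to the profile

### 3.1. Preliminaries

We use the Lasry–Lions identity [LL]. Let $(u,m)$ solve the equations in (1) with Hamiltonian $G$. Let $(u',m')$ solve them with errors $R$ and $R'$ added to the respective right-hand sides. Put

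$$
v=u-u',\qquad \mu=m-m',\qquad \mathbf J=m\,DG(Du)-m'DG(Du'),
$$

$$
e=\mu\,(m^r-m'^r)+m\,q(Du',Du)+m'\,q(Du,Du'),
$$

where $q(p,p')=G(p)-G(p')-DG(p')\cdot(p-p')$. Then

$$
\partial_t(v\mu)=\operatorname{div}(vD\mu-\mu Dv+v\mathbf J)-e+\mu R-vR'. \tag{6}
$$

All our Hamiltonians satisfy $\frac12I\le D^2G\le2I$, so $\frac14|p-p'|^2\le q(p,p')\le|p-p'|^2$.

Let $\kappa=(1+r)/2$ and $\sigma=m^\kappa-m'^\kappa$. We record three elementary facts, the first of which is the Cauchy–Schwarz inequality:

$$
\begin{gathered}
\mu\,(m^r-m'^r)\ge r\kappa^{-2}\sigma^2;\\
|\mu|\le C_\Lambda m'^{\,1-\kappa}|\sigma|\quad\text{and}\quad |m^r-m'^r|\le C_\Lambda m'^{\,\kappa-1}|\sigma|\quad\text{if }m\le\Lambda m';\\
m^{1+r}\le C\sigma^2\quad\text{if }m\ge2m'.
\end{gathered}\tag{7}
$$

**Lemma 3.1.** *Let $H$ be smooth and satisfy (2). Consider smooth data with $m_0>0$, of any mass. Classical solutions are smooth, unique and have $m>0$. The set of data admitting one is open, and the solution depends continuously on the data in $C^{2,1}$. If such data converge in $C^\infty$ to data with $m_0>0$, and the densities stay uniformly bounded, then the limit data admit a classical solution.*

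*Proof.* The first assertion follows from the maximum principle, Schauder estimates and (6).

Consider the linearized problem in parabolic Hölder spaces. Removing the compact term $rm^{r-1}\mu$ from its first equation leaves an invertible triangular system. The linearized problem is thus Fredholm of index zero, and it is injective by the linear version of (6). The inverse function theorem gives openness and continuity.

Finally, a bound on $m$ gives bounds on $u$ and $Du$ [LSU, Chapter V]. These give a Hölder bound and a positive lower bound for $m$, and then Schauder estimates of all orders. ∎

### 3.2. The linearized problem

Fix $(\bar H,\bar u,\bar m)$ from Theorem 2, with $\inf_{B_1}\bar u=0$. Constants may now depend on this solution. We may assume that

$$
N:=d-2/r>4 .
$$

We have $\bar m\asymp|x|^{-2/r}$ and $1/(r|x|)\le|D\bar u|\le C/|x|$. Hardy's inequality gives

$$
\int_{B_\rho}\bar m\frac{v^2}{|x|^2}\le C_\rho\int_{B_\rho}\bar m\,(|Dv|^2+v^2). \tag{8}
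$$

Let $Q_\rho=B_\rho\times(-\rho^2,\rho^2)$. We call $\{x=0\}$ the *axis*, and write $Q^*$ for $Q_1$ with the axis removed. Let $Z$ be the Hilbert space of pairs $z=(v,\sigma)$ on $Q^*$ with

$$
\|z\|^2=\int_{Q_1}\mathfrak e(z)<\infty,\qquad
\mathfrak e(z)=\bar m\Big(\frac{v^2}{|x|^2}+|Dv|^2\Big)+\sigma^2 .
$$

Define the zoom operator by $Sz(x,t)=(v,\,2^{-1-1/r}\sigma)(x/2,t/4)$. Then

$$
\|S^nz\|^2=\rho^{-N}\int_{Q_\rho}\mathfrak e(z),\qquad\rho=2^{-n}. \tag{9}
$$

Put $B=D\bar H(D\bar u)$ and $A=D^2\bar H(D\bar u)$. Let $X\subset Z$ consist of the pairs for which $v$ and $\mu=\kappa^{-1}\bar m^{1-\kappa}\sigma$ solve, in distributions on $Q^*$,

$$
-\partial_tv-\Delta v+B\cdot Dv=r\bar m^{r-1}\mu,\qquad
\partial_t\mu-\Delta\mu=\operatorname{div}\mathbf J,\qquad \mathbf J=\mu B+\bar mADv. \tag{10}
$$

This subspace is closed and $S$-invariant. Let $\Pi$ be the orthogonal projection onto it. Applying interior heat estimates alternately to the two equations shows that elements of $X$ are smooth on $Q^*$. Their $C^k$ norms on compact subsets are bounded by $C\|z\|$.

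A *cutoff* will mean a function $\chi=\chi_0^2$, where $\chi_0\in C_c^\infty(Q_1)$ and $D\chi_0=0$ near the axis. Write

$$
\Phi_\chi(v,\mu,\mathbf J)=\int v\mu\,(\partial_t\chi+\Delta\chi)+2\mu\,Dv\cdot D\chi-v\,\mathbf J\cdot D\chi .
$$

**Lemma 3.2.** *For $z\in X$ and every cutoff $\chi$,*

$$
\int\chi\,\big(r\kappa^{-2}\sigma^2+\bar mADv\cdot Dv\big)=\Phi_\chi(v,\mu,\mathbf J). \tag{11}
$$

*The operator $S:X\to X$ is compact.*

*Proof.* For test functions supported off the axis, (11) is the linear version of (6). Cut $\chi$ off at distance $\lambda$ from the axis. Since $|\mu|\le C\bar m^{1/2}|x||\sigma|$, the resulting error is at most $C\int_{|x|<2\lambda}\mathfrak e(z)$. This tends to zero, which proves (11).

Suppose $z_k\rightharpoonup0$ in $X$. Then $z_k\to0$ smoothly on compact subsets of $Q^*$. Near the axis,

$$
|v_k\mu_k|+\bar mv_k^2\le C|x|^2\mathfrak e(z_k).
$$

Hence $\Phi_\chi\to0$ and $\int\chi\bar mv_k^2\to0$. Take $\chi=1$ on $Q_{1/2}$. Then (11), (8) and (9) give $Sz_k\to0$. ∎

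### 3.3. One step of the zoom

Fix $K\ge1+(\log2)/r$. Call $(u,m)\in C^{2,1}(\overline{Q_1})^2$ *admissible* if $m>0$, $u\ge-K$, and it solves the equations in (1) for some $G\in C^2$ with

$$
G(0)=0,\qquad DG(0)=0,\qquad \tfrac12I\le D^2G\le2I,\qquad G=\bar H\ \text{ on }\{|p|\ge 1/(2r)\}.
$$

Its *deviation* is $z=(u-\bar u,\ m^\kappa-\bar m^\kappa)\in Z$. Its *rescaling* is

$$
\big(u-\tfrac{\log2}r,\ 2^{-2/r}m\big)(x/2,t/4).
$$

The rescaling has deviation $Sz$. Its Hamiltonian $G(2\,\cdot)/4$ belongs to the same class.

**Proposition 3.3.** *For each $\eta>0$ there is $\varepsilon_*>0$ with the following property. If an admissible pair has $\|z\|\le\varepsilon_*$, then its rescaling is admissible and*

$$
\|Sz-S\Pi z\|\le\eta\|z\|.
$$

*Proof.* Since $G(p)\le|p|^2$, we have

$$
(-\partial_t-\Delta)e^{-u}\le0. \tag{12}
$$

So $(e^{-u}-1)_+$ is a subsolution, and it is at most $e^K|v|$ because $\bar u\ge0$. The local maximum principle gives $u\ge-1$ on $Q_{1/2}$ when $\|z\|$ is small. Thus the rescaling is admissible.

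Take a sequence of admissible pairs with $\varepsilon=\|z\|\to0$. We omit the index and pass to subsequences freely. We may assume that $z/\varepsilon\rightharpoonup z_\infty=(v_\infty,\sigma_\infty)$, and that $m\to\bar m$ and $Dv\to0$ almost everywhere. Since $S\Pi$ is compact, it suffices to prove that

$$
z_\infty\in X,\qquad Sz/\varepsilon\to Sz_\infty\quad\text{strongly}. \tag{13}
$$

With $q=q(Du,D\bar u)$, the function $v$ satisfies

$$
-\partial_tv-\Delta v+B\cdot Dv+q=m^r-\bar m^r. \tag{14}
$$

**Step 1: large positive values.** Let $w=(v-1)_+$. We claim that

$$
\int_{Q_\rho}w^{s}=o(\varepsilon^2)\qquad\text{for }\rho<1,\quad 0<s\le2+2/r. \tag{15}
$$

The set $E=\{v>1\}$ has measure $O(\varepsilon^2)$. For each member of the sequence, $w$ vanishes near the axis. By (14),

$$
-\partial_tw-\Delta w+\tfrac18|Dw|^2\le F:=(m^r+C|x|^{-2})\mathbf 1_E .
$$

Since $F^{1+1/r}\le C\mathfrak e(z)$, we have $\int F^{1+1/r}=O(\varepsilon^2)$.

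Suppose that $0\le k\le2/r$ and that $\int_{Q_\rho}w^{k+2}=O(\varepsilon^2)$ for all $\rho<1$. This is true for $k=0$. Test the inequality with $w^k$ times a cutoff. Use $Fw^k\le F^{1+1/r}+w^{k(1+r)}\mathbf 1_E$ and $k(1+r)\le k+2$. This gives, for all $\rho<1$,

$$
\sup_{|t|<\rho^2}\int_{B_\rho}w^{k+1}+\int_{Q_\rho}w^k|Dw|^2=O(\varepsilon^2).
$$

The Hölder and Sobolev inequalities then give

$$
\int_{Q_\rho}w^{k+2+2(k+1)/d}=O(\varepsilon^{2+4/d}).
$$

Since $|E|=O(\varepsilon^2)$, every smaller positive power has integral $o(\varepsilon^2)$. Finitely many iterations reach $k=2/r$ and prove (15).

**Step 2: compactness off the axis.** Fix a compact set $\Gamma\subset Q^*$. Multiply $v$ by a function in $C_c^\infty(Q^*)$ equal to $1$ near $\Gamma$. By (7) and (14), the product solves a backward heat equation with source $g'+g''$, where

$$
\|g'\|_{L^2}=O(\varepsilon),\qquad\|g''\|_{L^1}=O(\varepsilon^2).
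$$

Here $g''$ contains $q$ and $(m^r-\bar m^r)\mathbf 1_{\{m>2\bar m\}}$. Let $v',v''$ be the corresponding heat potentials, so that $v=v'+v''$ on $\Gamma$. Fix $1<p<(d+2)/(d+1)$. Then

$$
v'/\varepsilon,\ Dv'/\varepsilon\ \text{ are precompact in }L^2(\Gamma),\qquad
\|v''\|_{L^p}+\|Dv''\|_{L^p}=O(\varepsilon^2). \tag{16}
$$

We may therefore assume that $(v,Dv)/\varepsilon\to(v_\infty,Dv_\infty)$ almost everywhere. Uniform integrability of $(v'/\varepsilon)^2$ and Chebyshev's inequality also give

$$
|\Gamma\cap\{|v|>s\}|=o(\varepsilon^2)\qquad\text{for each }s>0. \tag{17}
$$

On $\Gamma\cap\{v\le2\}$, the function $v$ is uniformly bounded, so $v^2\le 2v'^2+C|v''|^p$. On $\{v>2\}$ we use (15). Thus $(v/\varepsilon)^2$ is uniformly integrable on $\Gamma$. Since $\int_{|x|<\lambda}\bar mv^2\le\lambda^2\varepsilon^2$, we conclude that

$$
v/\varepsilon\to v_\infty\quad\text{in }L^2(Q_\rho,\bar m),\qquad\rho<1. \tag{18}
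$$

**Step 3: large densities.** We claim that

$$
\int_{Q_\rho\cap\{m>2\bar m\}}m\,(|v|+v^2)=o(\varepsilon^2),\qquad\rho<1. \tag{19}
$$

Fix $s>0$. By (7), the part where $|v|+v^2\le sm^r$ contributes at most $Cs\varepsilon^2$. On the remaining part,

$$
m\le C_s(|v|+v^2)^{1/r},\qquad |v|+v^2\ge cs|x|^{-2}.
$$

Where $v>2$, the contribution is $o(\varepsilon^2)$ by (15). Where $v\le2$, the bound $v\ge-K-\bar u$ forces $|x|\ge c_s>0$. There the integrand is bounded and $|v|\ge c_s$, so (17) applies. Letting $s\to0$ proves (19).

**Step 4: the energy bound and the limit equation.** Apply (6) to $(u,m)$ and $(\bar u,\bar m)$. For every cutoff,

$$
\int\chi e=\Phi_\chi(v,\mu,\mathbf J). \tag{20}
$$

The axis contributes nothing, because $|x|^{-2-2/r}\log|x|$ is integrable.

By (7), $\mu^2\le C(m+\bar m)\sigma^2$. On the support of $D\chi$ we have $|\mathbf J|\le C(|\mu|+m|Dv|)$. Moreover $e\ge\frac14(m+\bar m)|Dv|^2$ and $|D\chi|\le C\sqrt\chi$. Young's inequality and (19) yield

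$$
\int\chi e\le C\int_{\operatorname{supp}\chi}\big(\sigma^2+(m+\bar m)v^2\big)=O(\varepsilon^2). \tag{21}
$$

For $\Lambda\ge2$, (7) gives $\int_{\{m>\Lambda\bar m\}}m\le C\Lambda^{-r}\varepsilon^2$. Therefore

$$
\int_{\{m>\Lambda\bar m\}}\sqrt\chi\,m|Dv|\le C\Lambda^{-r/2}\varepsilon^2. \tag{22}
$$

Let $\mu_\infty,\mathbf J_\infty$ be associated with $z_\infty$ as in (10), and write $\mathbf 1_\Lambda=\mathbf 1_{\{m\le\Lambda\bar m\}}$. Recall that $G=\bar H$ near $D\bar u$. Multiplication by uniformly bounded functions that converge almost everywhere preserves weak $L^2$ convergence. Hence

$$
\frac{\mu\mathbf 1_\Lambda}\varepsilon\rightharpoonup\mu_\infty,\qquad
\frac{\mathbf J\mathbf 1_\Lambda}\varepsilon\rightharpoonup\mathbf J_\infty,\qquad
\frac{(m^r-\bar m^r)\mathbf 1_\Lambda}\varepsilon\rightharpoonup r\bar m^{r-1}\mu_\infty . \tag{23}
$$

The first convergence holds in $L^2(Q_1,\bar m^{-1})$, and the other two in $L^2_{\rm loc}(Q^*)$. On $\{m>\Lambda\bar m\}$, the functions $\mu$, $\mathbf J$ and $m^r-\bar m^r$ are $O(\varepsilon^2)$ in $L^1_{\rm loc}(Q^*)$. Also $\|q\|_{L^1}=O(\varepsilon^2)$. Passing to the limit in the equations gives $z_\infty\in X$.

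**Step 5: convergence of the energy.** We claim that

$$
\varepsilon^{-2}\Phi_\chi(v,\mu,\mathbf J)\to\Phi_\chi(v_\infty,\mu_\infty,\mathbf J_\infty). \tag{24}
$$

By (19), (21) and (22), the set $\{m>\Lambda\bar m\}$ contributes at most $C\Lambda^{-r/2}+o(1)$ to the left side. On its complement, the terms $v\mu$ and $v\mathbf J$ converge by (18) and (23).

For the term $\mu Dv$, use (16) with $\Gamma=\operatorname{supp}D\chi$. The part containing $Dv'$ converges. The other part is at most

$$
C\varepsilon^{-2}\|\mu\mathbf 1_\Lambda\|_{L^{p'}(\Gamma)}\|Dv''\|_{L^p}=o(1),
$$

because $\mu\mathbf 1_\Lambda$ is bounded on $\Gamma$ and tends to zero almost everywhere. Letting $\Lambda\to\infty$ proves (24).

Write $e/\varepsilon^2=e_1+e_2$, where $e_1=\mu(m^r-\bar m^r)/\varepsilon^2$. Then

$$
e_1\ge r\kappa^{-2}(\sigma/\varepsilon)^2,\qquad
\tfrac14\bar m|Dv/\varepsilon|^2\le e_2\to\bar mADv_\infty\cdot Dv_\infty\quad\text{a.e.}
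$$

By (11), (20) and (24), $\int\chi(e_1+e_2)$ converges to the left side of (11) for $z_\infty$. By weak lower semicontinuity and Fatou's lemma, each of the two parts converges separately.

The first part gives strong $L^2$ convergence of $\sqrt\chi\,\sigma/\varepsilon$. For the second, Scheffé's lemma shows that $\chi e_2$ converges in $L^1$. Vitali's theorem then gives strong $L^2$ convergence of $\sqrt{\chi\bar m}\,Dv/\varepsilon$. Together with (18) and (8), this proves (13). ∎

## 4. Smooth data with no classical solution

Assume first that $d$ is even. Fix a smooth radial function $\zeta$ with values in $[0,1]$, equal to $0$ on $B_1$ and to $1$ outside $B_2$. Apply Theorem 2 with a small absolute multiple of $\delta$ in place of $\delta$, and set

$$
H(p)=\tfrac12|p|^2+\zeta(4rp)\big(\bar H(p)-\tfrac12|p|^2\big).
$$

Then $H$ is smooth, satisfies (2) with $\delta/2$, and equals $\bar H$ for $|p|\ge1/(2r)$.

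The operator $\mathcal T=S\Pi$ is compact on $Z$. Choose $\alpha\in(1/2,1)$ that is not the modulus of an eigenvalue. Spectral decomposition gives an invariant splitting $Z=Z_u\oplus Z_s$ with $\dim Z_u<\infty$. It also gives $\eta>0$ and an equivalent norm $|z|=\max(|z^u|,|z^s|)$ such that

$$
|\mathcal Tz^u|\ge(\alpha+2\eta)|z^u|,\qquad|\mathcal Tz^s|\le(\alpha-2\eta)|z^s|. \tag{25}
$$

We have $(1,0)\in Z_u=\mathcal TZ_u\subset X$. In particular, $S$ is invertible on $Z_u$, and $|S^{-1}\xi|\le2|\xi|$ there.

### 4.1. A finite-dimensional family of data

**Proposition 4.1.** *There is $K$ such that the following holds for all sufficiently small $\rho=2^{-n}$, with $\varepsilon=\rho^d$. There is an affine family of smooth data $(m_0^\xi,u_T^\xi)$, indexed by $\xi\in Z_u$ with $|\xi|\le\varepsilon$, such that:*

1. *$m_0^\xi>0$, and $\int m_0^\xi\to1$ uniformly as $\rho\to0$.*
2. *If these data have a classical solution on $\mathbb T^d\times[-\rho^2,\rho^2]$, then its $n$-fold rescaling is admissible, and its deviation $z_0(\xi)$ satisfies $|z_0(\xi)-\xi|<\varepsilon/2$.*

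*Proof.* On the torus, $|x|$ denotes the distance to $0$. We choose three small parameters in the order $\ell,\rho,\lambda$, with $2\lambda<\ell\rho$. Constants $C$ are independent of all three, while $C_\ell$ may depend on $\ell$. The symbol $o_\lambda(1)$ denotes a quantity that tends to zero with $\lambda$, for fixed $\ell,\rho$ and uniformly in $\xi$.

**Step 1: extension to the torus.** Fix a small $R_0\le1/4$. Extend $(\bar u,\bar m)$ from $B_{R_0}$ to a pair $(u^0,m^0)$ that is smooth on $\mathbb T^d\setminus\{0\}$, with $m^0>0$ and $\int m^0=1$.

The equations in (1) recursively determine a formal power series in $t$ with this value at $t=0$. Let $(u^\flat,m^\flat)$ be its Taylor polynomial of degree $d$. This pair equals $(\bar u,\bar m)$ in $B_{R_0}$. Elsewhere it solves the equations up to $O(|t|^d)$.

Let $\hat\xi=S^{-n}\xi\in Z_u$, so that $|\hat\xi|\le\varepsilon/\rho$. Let $(\hat v,\hat\mu)$ be the associated solution of (10). Fix $\vartheta\in C_c^\infty(B_{R_0})$ equal to $1$ on $B_{R_0/2}$, and put

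$$
(\tilde v,\tilde\mu)=\vartheta\,(\hat v,\hat\mu)+\sum_{i=1}^dt^i(v_i,\mu_i)(x).
$$

Choose $(v_i,\mu_i)$ successively to cancel the coefficient of $t^{i-1}$ in the error in (10). These functions are linear in $\xi$ and supported in $\operatorname{supp}D\vartheta$. The remaining error is $O(|t|^d|\hat\xi|)$ and is supported in the same set.

We have $|S^i\hat\xi|\le\varepsilon/\rho$ for $0\le i\le n$. The interior estimates for these elements of $X$ give

$$
|x|^k|D^k\tilde v|+\frac{|\tilde\mu|}{\bar m}\le C_\ell\,\frac\varepsilon\rho
\qquad(k\le2,\quad \ell\rho\le|x|\le R_0,\quad |t|\le\rho^2). \tag{26}
$$

The right side tends to zero with $\rho$.

**Step 2: the data.** Write $\zeta_s=\zeta(\cdot/s)$ and define

$$
u^a=\zeta_\lambda u^\flat+(1-\zeta_\lambda)\tfrac1r\log\tfrac1\lambda+\zeta_{\ell\rho}\tilde v,\qquad
m^a=m^\flat+\zeta_{\ell\rho}\tilde\mu .
$$

The function $u^a$ is smooth and $|Du^a|\le C/|x|$, while $m^a\asymp|x|^{-2/r}$ remains singular. Set

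$$
u_T^\xi=u^a(\rho^2),\qquad
m_0^\xi=\zeta_\lambda\,m^a(-\rho^2)+(1-\zeta_\lambda)\inf_{B_{2\lambda}}\bar m .
$$

These data are smooth, affine in $\xi$, and satisfy assertion 1.

Let $(u,m)$ be a classical solution with these data. We have $e^{-u_T^\xi}\le C(|x|+\lambda)^{1/r}$. By (12) and comparison with the heat equation,

$$
u\ge-C\ \text{ everywhere},\qquad e^{-u}\le C\rho^{1/r}\ \text{ on }Q_\rho .
$$

Hence the $n$-fold rescaling is admissible for a fixed $K$.

**Step 3: the errors.** The pair $(u^a,m^a)$ solves the equations with errors $R_1$ and $\operatorname{div}R_2+R_3$. We measure them by

$$
\mathcal R^2=\iint m^a|x|^2R_1^2+\frac{|R_2|^2+|x|^2R_3^2}{m^a},
$$

where double integrals are over $\mathbb T^d\times(-\rho^2,\rho^2)$. Define

$$
\omega(\ell)^2=\sup_{\xi'\in Z_u,\ |\xi'|\le1}\int_{Q_1\cap\{|x|<2\ell\}}\mathfrak e(\xi').
$$

Since $Z_u$ is finite-dimensional, $\omega(\ell)\to0$ as $\ell\to0$. There are four contributions to $\mathcal R$.

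(a) The Taylor errors are supported in $\{|x|\ge R_0/2\}$ and contribute $O(\rho^{2d})$.

(b) The commutators of $\zeta_{\ell\rho}$ with (10) are supported in $\{\ell\rho\le|x|\le2\ell\rho\}$. Write the term containing $D\hat\mu$ in divergence form. They then satisfy

$$
|R_1|\le C\Big(\frac{|D\hat v|}{|x|}+\frac{|\hat v|}{|x|^2}\Big),\qquad
|R_2|\le C\,\frac{|\hat\mu|+\bar m|\hat v|}{|x|},\qquad
|R_3|\le C\Big(\frac{|\hat\mu|}{|x|^2}+\frac{\bar m|D\hat v|}{|x|}\Big).
$$

By (9), they contribute at most $C\omega(\ell)\rho^{N/2}\varepsilon$.

(c) By (26), the nonlinear remainders satisfy

$$
|x|^2|R_1|+|x||R_2|/\bar m\le C_\ell(\varepsilon/\rho)^2.
$$

They contribute at most $C_\ell(\varepsilon/\rho)^2$.

(d) In $B_{2\lambda}$, the smoothing of $\bar u$ gives $|R_1|\le C|x|^{-2}$ and $|R_2|\le C\bar m/|x|$. This contributes $o_\lambda(1)$.

Since $\varepsilon=\rho^d$, we obtain

$$
\mathcal R\le C\omega(\ell)\rho^{N/2}\varepsilon+C_\ell(\varepsilon/\rho)^2+o_\lambda(1),\qquad |R_1|\le C(m^a)^r. \tag{27}
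$$

**Step 4: stability.** Put $V=u-u^a$, $M=m-m^a$, $\Sigma=m^\kappa-(m^a)^\kappa$, and

$$
E=\iint\Sigma^2+m^a|DV|^2,\qquad E'=\iint m^a\frac{V^2}{|x|^2}.
$$

Integrate the equation for $V$ over the torus. Since $V(\rho^2)=0$, (7) gives

$$
\sup_t\Big|\int V\Big|\le C\iint\Big(\frac{|DV|}{|x|}+|DV|^2+|m^r-(m^a)^r|+|R_1|\Big)\le C(\sqrt E+E+\mathcal R).
$$

By the Hardy and Poincaré inequalities,

$$
\sqrt{E'}\le C(\sqrt E+E+\mathcal R). \tag{28}
$$

Now integrate (6). The axis again contributes nothing, so

$$
cE\le\int VM\big|_{t=-\rho^2}+\iint (MR_1+R_2\cdot DV-R_3V).
$$

At the initial time, $M$ is supported in $B_{2\lambda}$, with $-\bar m\le M\le0$ and $-V\le C\log(2/|x|)$ there. The boundary term is thus bounded above by $o_\lambda(1)$.

Splitting at $m=\Lambda m^a$ and using (7) and (27), we find

$$
\iint|MR_1|\le C_\Lambda\mathcal R\sqrt E+C\Lambda^{-r}E .
$$

Fix $\Lambda$ large enough to absorb the last term. Then (28) gives

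$$
E\le o_\lambda(1)+C\mathcal R\,(\sqrt E+E+\mathcal R).
$$

As $\mathcal R$ is small, it follows that $\sqrt{E+E'}\le C\mathcal R+o_\lambda(1)$.

**Step 5: conclusion.** On $Q_\rho$, the deviation of $(u^a,m^a)$ differs from $\hat\xi$ through the cutoff $\zeta_{\ell\rho}$, the quadratic remainder in $(m^a)^\kappa$, and the smoothing in $B_{2\lambda}$. After rescaling, these terms have norms at most $C\omega(\ell)\varepsilon$, $C_\ell(\varepsilon/\rho)^2$ and $o_\lambda(1)$. Together with Step 4 and (9), this gives

$$
|z_0(\xi)-\xi|\le\big(C\omega(\ell)+C_\ell\,\rho^{\,d-2-N/2}\big)\varepsilon+o_\lambda(1).
$$

The exponent $d-2-N/2$ is positive. Choosing $\ell$, then $\rho$, then $\lambda$ makes the right side smaller than $\varepsilon/2$. ∎

### 4.2. Proof of Theorem 1

Take $\rho$ so small that Proposition 3.3 applies to every admissible pair with $|z|\le\varepsilon$ and gives

$$
|Sz-\mathcal Tz|\le\eta|z|. \tag{29}
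$$

Suppose that all the data in Proposition 4.1 have classical solutions. By Lemma 3.1, the maps $z_j(\xi)=S^jz_0(\xi)$ are continuous. Put $\varepsilon_j=\alpha^j\varepsilon/2$ and

$$
U_j=\{\xi\in Z_u:\ |\xi|<\varepsilon,\ \ |z_i^u(\xi)|<\varepsilon_i\ \text{ for }0\le i\le j\}.
$$

Proposition 4.1 implies that $|z_0^s|<\varepsilon_0$ and $\overline{U_0}\subset\{|\xi|<\varepsilon\}$. By homotopy to the identity and excision, it also implies that $\deg(z_0^u,U_0,0)=1$.

By induction, (25) and (29) show that on $\overline{U_j}$, for every $i\le j$, the deviation $z_i$ belongs to an admissible pair and $|z_i|\le\varepsilon_i$.

On $\partial U_j$ we must have $|z_j^u|=\varepsilon_j$. Indeed, equality at an earlier index $i$ would give $|z_{i+1}^u|\ge(\alpha+\eta)\varepsilon_i>\varepsilon_{i+1}$. Therefore

$$
|z_{j+1}^u-\mathcal Tz_j^u|\le\eta\varepsilon_j<|\mathcal Tz_j^u|\qquad\text{on }\partial U_j .
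$$

Homotopy and excision give

$$
\deg(z_{j+1}^u,U_{j+1},0)=\deg(z_{j+1}^u,U_j,0)=\pm\deg(z_j^u,U_j,0).
$$

Every $U_j$ is thus nonempty, so there is $\xi\in\bigcap_j\overline{U_j}$. For this $\xi$, we have $z_j\to0$ in $Z$.

On the other hand, the classical density is bounded, so its successive rescalings tend uniformly to zero. The second component of $z_j$ therefore tends to $-\bar m^\kappa\ne0$. This is a contradiction. Hence some member of the family has no classical solution, with horizon $T=2\rho^2$.

To normalize the mass, let $s=\int m_0$ and apply the symmetry

$$
(u,m,H)\mapsto\big(s^{-r}u,\ m/s,\ s^{-r}H(s^r\,\cdot)\big).
$$

Since $s\to1$ as $\rho\to0$, the new Hamiltonian satisfies (2).

If $d$ is odd, take an example in dimension $d-1$ and add $p_d^2/2$ to $H$. By uniqueness, a classical solution would be independent of $x_d$, which is impossible.

Finally, join the data $(1,0)$ to $(m_0,u_T)$ by a line segment. The first data have the solution $m=1$, $u=T-t$. By Lemma 3.1 there is a first point of the segment with no classical solution, and $\max m\to\infty$ as that point is approached. ∎

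### 4.3. Proof of Corollary 3

Let $d$ be even, and take $(u^0,m^0)$ from Step 1 of Proposition 4.1. The function

$$
g=\Delta m^0+\operatorname{div}(m^0DH(Du^0))
$$

is smooth and vanishes near $0$. It has mean zero, because the flux through $\partial B_s$ is $O(s^{N-2})$. The complement of a small closed ball is connected, so $g$ is the divergence of a smooth field vanishing near $0$. Write this field as $-m^0b$, and set

$$
V=-\Delta u^0+H(Du^0)+b\cdot Du^0-(m^0)^r .
$$

Both $b$ and $V$ are smooth and vanish near $0$. The triple $(u^0,m^0,0)$ solves the stationary system away from $0$.

Suppose $(u,m,\lambda)$ is a classical solution, and integrate the stationary form of (6) for these two solutions. The origin contributes nothing, and $\lambda$ drops out because the masses agree. We obtain $\int e=0$, so $m=m^0$. This is impossible because $m^0$ is unbounded. Odd dimensions follow by adding a variable, as above. ∎
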